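\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[section]
\newtheorem*{Thbis}{Theorem}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Alg}{ALGORITHM}
\newtheorem*{Rk}{Remark}
\newtheorem*{Rks}{Remarks}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Cl}{\mathcal{C}}

\title{\textbf{Frozen percolation on hyperbolic random planar maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Aldous's frozen percolation, the edges of an infinite graph open at independent uniform times, but clusters stop growing once they are infinite. This process exists on the $3$-regular tree and does not exist on the square lattice. We construct it on a family of one-ended planar graphs, the hyperbolic Boltzmann maps with bounded even face degrees. We then compute the law of the time at which the root edge freezes, and prove that the finite clusters have a critical tail at every time after the percolation threshold. The proofs combine the spatial Markov property with a peeling exploration that keeps the edge labels hidden.
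\end{abstract}

\section{Introduction}

This paper deals with frozen percolation on infinite random planar maps. The model is due to Aldous \cite{Ald}. The edges of an infinite graph receive independent labels $U_e$, uniform on $[0,1]$. All edges are closed at time $0$, and $e$ opens at time $U_e$ unless one of its endpoints then belongs to an infinite open cluster. Infinite clusters are therefore \textit{frozen} as soon as they form. Our graphs are the \textit{hyperbolic Boltzmann maps}. They are the bipartite counterparts of the hyperbolic triangulations of \cite{CurPSHT}, and they arise as local limits of uniform maps of high genus \cite{BL}. Section \ref{SecDef} contains the definitions. We address two questions: the existence of the process, and the law of its clusters.

\medskip

Existence is not automatic. The state of an edge depends on infinitely many other edges, in a way that is not monotone. The first answer was obtained on a tree.

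\begin{Thbis}[\cite{Ald}]
Frozen percolation exists on the $3$-regular tree. At every time after $1/2$, its finite clusters are distributed as those of critical percolation.
\end{Thbis}

On $\mathbb{Z}^2$, Benjamini and Schramm observed that no such process exists (see \cite{BT}). The problem of deciding on which other graphs it exists has remained largely open. The constructions we know concern trees \cite{Ald,RST,RSS} or mean-field models \cite{Rat}, while work on planar lattices has turned to variants in which large finite clusters freeze \cite{BLN,Kis,BKN}. To our knowledge, the process has not been constructed on any unimodular one-ended graph with percolation threshold smaller than $1$. Section \ref{SecExist} provides such graphs.

\begin{Th}\label{ThExist}
Let $M$ be the hyperbolic Boltzmann map associated with a subcritical weight sequence of finite support, equipped with independent uniform labels. There is a random family of freezing times $(T_v)$, coupled with the labelled map, which is almost surely a frozen percolation. The joint law is invariant under re-rooting.
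\end{Th}

In particular, for almost every realization of $M$, frozen percolation exists on that fixed graph.

\medskip

In the last section we solve this process. Let $W_n$ be the partition function of finite Boltzmann maps with a boundary of length $n$, and let $\rho$ be its exponential growth rate. Let $y>\rho$ be the corresponding rate for infinite maps, see (\ref{Defy}). For $p\in(0,1)$ and $\omega\geq\rho$, set
\begin{equation}\label{DefG}
G(\omega):=\sum_{n\geq0}W_n\,\omega^{-n-1},\qquad z_p(\omega):=\omega+\frac{1-p}{p}\,G(\omega).
\end{equation}
The function $z_p$ reaches its minimum $m_p$ at a unique point $u_p>\rho$. Define $p_c$ and $\kappa$ by
$$\frac{p_c}{1-p_c}=-G'(y),\qquad \kappa:=\frac{1}{2y\sqrt{y^2-\rho^2}}.$$
Let $T$ be the first time at which an endpoint of the root edge is frozen, with $T=1$ if this does not happen before time $1$. For $p<T$, let $\Cl_p$ be the union of the root edge and of the clusters of its endpoints at time $p$. This finite map has exactly one face that contains infinitely many vertices of $M$, and we denote the degree of this face by $2K_p$.

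\begin{Th}\label{ThExact}
The process constructed in Theorem \ref{ThExist} has the following properties.
\begin{enumerate}
\item On $[0,1)$, the law of $T$ has the density
$$p\longmapsto\kappa\,\sqrt{\frac{m_p^3}{p(1-p)^3\,G''(u_p)}}\;\mathbf{1}_{\{p>p_c\}}.$$
\item For every $p\in[p_c,1)$,
$$\P(T>p,\ K_p>\ell)\underset{\ell\to\infty}{\sim}\frac{\kappa\,m_p^2}{\sqrt{\pi\ell}}.$$
\end{enumerate}
\end{Th}

Nothing freezes before $p_c$, and infinite clusters appear with positive probability immediately afterwards. So $p_c\in(0,1)$ is the annealed threshold of Bernoulli bond percolation on $M$. The second statement says that the tail observed at $p_c$ persists at all later times, which is the self-organized criticality found by Aldous on the tree.

For quadrangulations with weight $g\in(0,1/12)$ per face, put $\lambda=(1-\sqrt{1-12g})/6$. Then $\rho^2=4\lambda/g$, $y^2=(1-2\lambda)/g$ and
$$G(\omega)=\tfrac12\Big(\omega-g\omega^3+g(\omega^2-y^2)\sqrt{\omega^2-\rho^2}\Big),\qquad \frac{p_c}{1-p_c}=1-3\lambda-\sqrt{(1-2\lambda)(1-6\lambda)}.$$

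\medskip

The proof of Proposition \ref{PropWalk} follows the method used by Richier \cite{Ric}, after Angel and Curien \cite{AC}, to compute percolation thresholds on half-planar maps. Colours on the boundary are revealed one at a time and only closed elements are peeled. The rest of the boundary then stays free, and the threshold is read from the drift of a one-dimensional walk. Two observations relate this method to frozen percolation. First, learning that a finite set is not frozen reveals nothing about the labels inside it, so the boundary is still free. Second, the walk has a family of exponential tilts indexed by $\omega$, and it is centred exactly when $\omega=u_p$. Ordinary percolation corresponds to the tilt $y$. Freezing lowers the tilt just enough to keep the walk centred, and existence comes from the fact that $u_p$ is strictly decreasing in $p$.

\begin{Rks}
We obtain the process as a subsequential limit of models in which freezing happens at finitely many times. Models with a discrete set of freezing times were studied on trees in \cite{RSS}. The description of percolation clusters as Boltzmann maps comes from \cite{BCM,CR}, and M\'enard \cite{Men} used maps with two boundaries to describe finite clusters of an infinite triangulation. Ordinary percolation on hyperbolic half-planar triangulations was analysed by Ray \cite{Ray}.

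Theorem \ref{ThExact} holds for every subsequential limit. We do not claim that the whole process is unique, or that it is a function of the labelled map. On the tree, Aldous's process is not a function of the labels \cite{RST}. Our argument needs the spatial Markov property, and does not settle the cases of $\mathbb{Z}^d$, $d\geq3$, or of deterministic hyperbolic lattices. It also fails for the uniform infinite planar quadrangulation, where $u_p$ is constant above the threshold and where we expect that the process does not exist.
\end{Rks}

\section{Random planar maps and frozen percolation}\label{SecDef}

We collect here the facts on Boltzmann maps that we use, and define the frozen process and its approximations.

\subsection{Definitions and Boltzmann weights}

All maps are planar, bipartite and locally finite, and all infinite maps are one-ended. A map \textit{with a boundary} of length $n$ has a distinguished external face of degree $n$, with a marked corner. The boundary consists of $n$ \textit{sides} of edges, and a boundary edge contributes two sides exactly when it is a bridge. The boundary is \textit{simple} if it is a cycle.

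Let $\mathbf{q}=(q_2,q_4,\ldots)$ be nonnegative weights. The weight $w(\m)$ of a finite map is the product of $q_{\deg f}$ over its faces $f$ that are not distinguished. We write $W_n$ for the total weight of finite maps with a boundary of length $n$, with $W_0=1$ and $W_n=0$ for odd $n$. We write $W_{n,k}$ for the total weight of finite maps with two distinguished faces of degrees $n$ and $k$, each with a marked corner. The sequence $\mathbf{q}$ is \textit{admissible} if $W_2<\infty$.

\begin{Thbis}[\cite{CF}, \cite{CurBook}]
For every admissible sequence, of finite support or not, the limit $\rho=\lim_\ell W_{2\ell}^{1/(2\ell)}$ exists in $(0,\infty)$, and for $\ell,k\geq1$,
\begin{equation}\label{Cyl}
W_{2\ell,2k}=\frac{\ell k}{\ell+k}\binom{2\ell}{\ell}\binom{2k}{k}\Big(\frac{\rho}{2}\Big)^{2\ell+2k}.
\end{equation}
\end{Thbis}

An admissible sequence is \textit{subcritical} if $W_{2\ell}$ is equivalent to a constant times $\rho^{2\ell}\ell^{-3/2}$; see \cite{CR} for equivalent definitions. From now on, $\mathbf{q}$ is subcritical and has finite support, and $q_k>0$ for some $k\geq4$.

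The function $G$ of (\ref{DefG}) is then finite and strictly convex on $[\rho,\infty)$, and $-G'$ is a decreasing bijection from $(\rho,\infty)$ to $(0,\infty)$. The minimizer $u_p$ of $z_p$ is given by
\begin{equation}\label{Defu}
-G'(u_p)=\frac{p}{1-p}.
\end{equation}
Hence $p\mapsto u_p$ is a smooth and \textbf{strictly decreasing} bijection from $(0,1)$ to $(\rho,\infty)$.

\subsection{Hyperbolic maps and spatial Markov property}

Let $y$ be the unique solution in $(\rho,\infty)$ of
\begin{equation}\label{Defy}
\sum_{k}q_k\,y^{k-2}+\frac{2G(y)}{y}=1.
\end{equation}
By (\ref{Defu}), we have $u_{p_c}=y$. For $\ell\geq1$, set
\begin{equation}\label{DefC}
C_{2\ell}:=\sum_{i=0}^{\ell-1}\binom{2i}{i}\Big(\frac\rho2\Big)^{2i}y^{2(\ell-1-i)},\quad\text{so that}\quad\sum_{\ell\geq1}C_{2\ell}\,\omega^{-2\ell-1}=\frac{1}{(\omega^2-y^2)\sqrt{\omega^2-\rho^2}}
\end{equation}
for $\omega>y$. A \textit{hole} in a map with a boundary is a second distinguished face whose contour is a cycle. It can be filled with any map whose boundary, simple or not, has the same length. The following result is proved with the lazy peeling process of \cite{Bud}.

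\begin{Thbis}[\cite{CurBook}, \cite{BL}]
For every even $n\geq2$, there is a unique measure $\mathsf{W}_n$ of total mass $C_n$ on infinite maps with a boundary of length $n$ with the following property. If $\mathfrak{e}$ is a finite map with a boundary of length $n$ and a hole of length $k$, the set of maps obtained by filling this hole with an infinite map has measure $w(\mathfrak{e})C_k$.
\end{Thbis}

Note that $C_2=1$. The \textit{hyperbolic Boltzmann map} $M$ is obtained from a sample of $\mathsf{W}_2$ by gluing the two boundary edges together to form the oriented root edge. Since weights do not depend on the root, the law of $M$ is \textit{invariant under re-rooting}: it is preserved when the root edge is reversed, or replaced by the next edge around its origin. These two moves lead to every oriented edge. Thus, for an invariant law, an almost sure property of the root edge holds almost surely for all edges.

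\medskip

A \textit{hull} of an infinite map is a finite connected submap that contains the boundary (the root edge, in the case of $M$), and all of whose faces but one are faces of the infinite map. The degree of the exceptional face is the \textit{perimeter} of the hull. Its contour need not be a cycle. The content of this face is an infinite map $E$ with a simple boundary, called the \textit{exterior}. Let $\mathsf{S}_k$ be the restriction of $\mathsf{W}_k$ to maps with a simple boundary, and let $S_k$ be its mass.

\begin{Lem}[Spatial Markov property]\label{LemMarkov}
Let $\h$ be a finite map with a boundary of length $n$ and a second distinguished face of degree $k$, with a marked corner. For every measurable $\Phi\geq0$,
$$\int\sum\Phi(E)\,d\mathsf{W}_n=w(\h)\int\Phi\,d\mathsf{S}_k,$$
where the sum runs over the occurrences of $\h$ as a hull, and $E$ is the corresponding exterior.
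\end{Lem}

\begin{proof}
Let $\mathfrak{e}$ be a finite map with a simple boundary of length $k$ and a hole of length $k'$ that does not touch the boundary. Let $\Phi$ be the indicator that $E$ is obtained by filling this hole. Gluing $\mathfrak{e}$ into $\h$ gives a map with a hole. An occurrence of $\h$ with $\Phi(E)=1$ is a way to obtain the infinite map by filling this hole, and there is at most one such way. Both sides therefore equal $w(\h)w(\mathfrak{e})C_{k'}$. Since $E$ is locally finite and one-ended, these functions $\Phi$ determine its distribution.
\end{proof}

In what follows, edges always carry independent uniform labels, and we keep the notation $\mathsf{W}_n$, $\mathsf{S}_k$ for the resulting measures on labelled maps.

\begin{Lem}\label{LemGeo}
\begin{enumerate}
\item Almost surely, $M$ has finitely many hulls of each perimeter.
\item If $p<y^{-2}$, the edges with label at most $p$ form no infinite component, almost surely in $M$ and almost everywhere under each $\mathsf{S}_k$.
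\end{enumerate}
\end{Lem}

\begin{proof}
By Lemma \ref{LemMarkov}, the mean number of hulls of perimeter $k$ is $W_{2,k}S_k/k<\infty$. A self-avoiding path of $j$ edges that starts with the root edge is a hull of weight $1$ and perimeter $2j$. The mean number of such paths with all labels at most $p$ is $p^jS_{2j}\leq p^jC_{2j}=O((py^2)^j)$. This and re-rooting give the second claim for $M$. The exteriors of these paths are distributed according to $\mathsf{S}_{2j}$, so the claim also holds under these measures.
\end{proof}

\subsection{Frozen percolation}

Let $\mathcal{G}$ be a locally finite graph with labels in $(0,1)$. Given a family $(T_v)$ of numbers in $[0,1]$ indexed by the vertices, we say that an edge $e$ with endpoints $v,v'$ is \textit{open at time $p$} if $U_e\leq\min(p,T_v,T_{v'})$.

\begin{Def}\label{DefFrozen}
The family $(T_v)$ is a frozen percolation if $U_e\neq\min(T_v,T_{v'})$ for every edge $e=vv'$, and if for every vertex $v$ and every $p\in[0,1)$,
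$$\text{the open cluster of $v$ at time $p$ is infinite}\quad\Longleftrightarrow\quad p\geq T_v.$$
\end{Def}

This is Aldous's rule. If $U_e<\min(T_v,T_{v'})$, both endpoints are in finite clusters at time $U_e$ and the edge opens. Otherwise, one of them is already in an infinite cluster and the edge stays closed.

The rule becomes unambiguous when freezing is allowed only at finitely many times.

\begin{Alg}[Discrete freezing]\label{AlgFreeze}
Fix $N\geq1$, let $p_j=j2^{-N}$, and let $V_0$ be the vertex set of $\mathcal{G}$. For $j=1,\ldots,2^N-1$, consider the graph formed by $V_{j-1}$ and the edges with both endpoints in $V_{j-1}$ and label at most $p_j$.
\begin{itemize}
\item The vertices of its infinite components receive the time $T^N_v=p_j$.
\item The other vertices form the set $V_j$.
\end{itemize}
The vertices that remain at the end receive the time $T_v^N=1$.
\end{Alg}

We define open edges from $(T_v^N)$ as above. The following properties are immediate.
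\begin{itemize}
\item[(D1)] The two endpoints of an edge that is open at some time have the same value of $T^N$.
\item[(D2)] If $T_v^N<1$, the cluster of $v$ at time $T_v^N$ is infinite.
\item[(D3)] If $T_v^N>p_j$, the cluster of $v$ at time $p_j$ is finite.
\end{itemize}
For a finite set of vertices $H$, let $T^N(H):=\min_{v\in H}T^N_v$. The next lemma is what allows us to keep labels hidden.

\begin{Lem}\label{LemHidden}
Let $\mathcal{G}/H$ be the labelled graph obtained by merging $H$ into a single vertex $o$ and deleting the edges with both endpoints in $H$. Then $T^N(H)$ is the time given to $o$ by Algorithm \ref{AlgFreeze} in $\mathcal{G}/H$. Moreover, as long as $p_j<T^N(H)$, the sets $V_j$ of the two graphs coincide outside $H$. In particular, $T^N(H)$ does not depend on the edges inside $H$ or on their labels.
\end{Lem}

\begin{proof}
Suppose that $V_{j-1}$ contains $H$ in the first graph and $o$ in the second, and that the two sets coincide elsewhere. At step $j$, the components that avoid $H$ are the same in both graphs. The component of $o$ is the union of the finitely many components that meet $H$. So $o$ is frozen at step $j$ if and only if some vertex of $H$ is. If it is not, the hypothesis holds for $V_j$.
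\end{proof}

For the map $M$, we define $T^N$, $\Cl_p^N$ and $K^N_p$ from $(T_v^N)$ in the way that $T$, $\Cl_p$ and $K_p$ were defined in the introduction. The quantity $K_p^N$ makes sense whenever $\Cl_p^N$ is finite.

\section{Existence of frozen percolation}\label{SecExist}

We want to let $N$ tend to infinity in Algorithm \ref{AlgFreeze}. The danger is that large finite clusters, which the algorithm does not freeze, become infinite in the limit and keep growing. We rule this out with an exact identity for the perimeter of the unfrozen cluster.

\subsection{Peeling process}

We start with finite maps. Fix $p\in(0,1)$ and let
$$W^p_n:=\sum_{\m}w(\m)\,p^{\#\{\text{boundary edges of }\m\}},$$
where $\m$ runs over finite maps with a boundary of length $n$. This is the weight of those whose boundary labels are all at most $p$.

Read the sides of the boundary in order, starting from the marked corner, and colour them independently, black with probability $p$ and white otherwise. Call the colouring \textit{valid} if every white side is the second side of a bridge. A colouring is valid with probability $p^{\#\{\text{boundary edges}\}}$, so $W_n^p$ is the total weight of maps with a valid colouring. We explore such a map in the manner of \cite{AC,Ric}.

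\begin{Alg}[Peeling along the boundary]\label{AlgPeel}
Start with an empty black segment. For each side in turn, reveal its colour.
\begin{itemize}
\item If it is black, append it to the black segment without peeling it.
\item If it is white, peel it, that is, reveal the side to which it is glued. Remove this bridge, together with the map that it separates from the marked corner, and delete the corresponding sides from the black segment.
\end{itemize}
\end{Alg}

By planarity, a white side is glued to a side that is still in the black segment. If $j$ sides of the segment lie between the two, the removed map is an arbitrary map with a boundary of length $j$. The length of the black segment is therefore a nonnegative path started at $0$, with steps
\begin{equation}\label{Steps}
+1\ \text{ of weight }p,\qquad -(j+1)\ \text{ of weight }(1-p)W_j\quad(j\geq0).
\end{equation}
If the path ends at height $i$, what remains is an arbitrary map with a boundary of length $i$. Conversely, the path and all these maps determine the coloured map. Thus
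\begin{equation}\label{Paths}
W_n^p=\sum_{i\geq0}P_n(i)\,W_i,
\end{equation}
where $P_n(i)$ is the total weight of nonnegative paths of $n$ steps from $0$ to $i$.

If the weight of a step $x$ is multiplied by $\omega^x$, the weights (\ref{Steps}) sum to $pz_p(\omega)$. After normalization, we get a random walk with drift $\omega z_p'(\omega)/z_p(\omega)$, which vanishes exactly at $\omega=u_p$.

\begin{Prop}\label{PropWalk}
For every $\omega\geq u_p$,
$$p\sum_{n\geq0}W^p_n\,\big(pz_p(\omega)\big)^{-n-1}=G(\omega).$$
Moreover, $\limsup_n(W^p_n)^{1/n}=pm_p$.
\end{Prop}

\begin{proof}
For $\zeta>0$, let $\xi\in(0,\infty]$ be the total weight of paths from $0$ stopped at their first visit to $1$, with an extra factor $\zeta$ per step. The only positive step is $+1$, so the same quantity for the first visit to $i+1$ is $\xi^{i+1}$. Reversing the order of the steps of such a path gives a step $+1$ followed by a path counted by $P_n(i)$. Hence $p\sum_nP_n(i)\zeta^{n+1}=\xi^{i+1}$, and (\ref{Paths}) gives
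$$p\sum_{n\geq0}W_n^p\,\zeta^{n+1}=\sum_{i\geq0}W_i\,\xi^{i+1}.$$
By the usual first step decomposition, $\xi$ is the smallest solution in $(0,\infty]$ of
$$\xi=\zeta\Big(p+(1-p)\sum_{j\geq0}W_j\,\xi^{j+2}\Big).$$
For finite $\xi$, this equation reads $pz_p(1/\xi)=1/\zeta$. If $1/\zeta=pz_p(\omega)$ with $\omega\geq u_p$, the smallest solution is $\xi=1/\omega$, which proves the identity. If $1/\zeta<pm_p$, there is no finite solution and the series diverges.
\end{proof}

We next describe the cluster of the boundary as a Boltzmann map, following \cite{BCM,CR}. Let $q_k(p)$ be the total weight of finite maps with a simple boundary of length $k$, each counted with a factor $1-p$ for every inner edge that has an endpoint on the boundary. This is the weight of the possible contents of a face of degree $k$ in a cluster. Decomposing a map along the cluster of its boundary, we see that $W_n^p$ is the partition function of maps with a weight $p$ per edge and $q_k(p)$ per internal face of degree $k$.

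Let $W^p_{n,k}$ be the partition function with two distinguished faces for the same weights. The edge weight can be absorbed as a factor $p^{k/2}$ in every face of degree $k$, including the distinguished ones. So (\ref{Cyl}) applies to $W^p_{n,k}$, with $\rho$ replaced by the growth rate $pm_p$ of $W_n^p$. In particular,
\begin{equation}\label{Ratio}
\frac{W^p_{2\ell,2k}}{W^p_{2,2k}}=\frac{\ell(k+1)}{2(k+\ell)}\binom{2\ell}{\ell}\Big(\frac{pm_p}{2}\Big)^{2\ell-2}.
\end{equation}

\subsection{Perimeter of the unfrozen cluster}

For $k\geq1$ and $x\in[0,1]$, let
$$\Gamma_k(x):=\sum_{\ell\geq1}\frac{k+1}{k+\ell}\binom{2\ell}{\ell}\Big(\frac x2\Big)^{2\ell},\qquad\Gamma_\infty(x):=\frac{1}{\sqrt{1-x^2}}-1.$$
The functions $\Gamma_k$ increase to $\Gamma_\infty$, uniformly on compact subsets of $[0,1)$. Since $\binom{2\ell}{\ell}4^{-\ell}\geq1/(2\sqrt\ell)$, keeping the terms $\ell\leq k$ gives
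\begin{equation}\label{GammaLow}
\Gamma_k(1)\geq\sqrt k/4.
\end{equation}
For $p'\in(0,1)$, let $b_k$ be the $\mathsf{S}_k$-measure of the event $\{T^N(\partial E)>p'\}$, where $\partial E$ is the set of boundary vertices. Set
$$F^N_{p'}(\omega):=\sum_k\frac{b_k}{k}\,G(\omega)^k\in[0,\infty].$$
The point of the next identity is that its right-hand side does not depend on $p$.

\begin{Prop}\label{PropKey}
Let $0<p\leq p'<1$, where $p'$ is a multiple of $2^{-N}$. For every $\omega\geq u_p$,
\begin{equation}\label{Key}
\frac{1}{m_p^2}\,\E\Big[\Gamma_{K_p^N}\Big(\frac{m_p}{z_p(\omega)}\Big)\,;\ T^N>p'\Big]=F^N_{p'}(\omega).
\end{equation}
\end{Prop}

\begin{proof}
Let $A_n$ be the $\mathsf{W}_n$-measure of the event that all boundary labels are at most $p$ and all boundary vertices satisfy $T_v^N>p'$. We compute $A_n$ in two ways.

\medskip

\textbf{1. Decomposition along the boundary.} The boundary is a tree-like union of cycles and bridges. Since the map is one-ended, exactly one of these cycles, of length $k$ say, bounds an infinite map $E$. The rest consists of $k$ finite maps with a boundary, possibly trivial, attached to the vertices of the cycle. Together with the cycle, they form a hull $\h$.

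An infinite cluster that meets $\h$ meets the cycle. By (D1), (D2) and Lemma \ref{LemHidden}, the condition on freezing times is thus equivalent to $T^N(\partial E)>p'$, computed in $E$ alone. It does not involve the labels of $\h$. We apply Lemma \ref{LemMarkov} and sum over the attached maps. There are $n$ choices for the marked corner of the boundary and $k$ for that of $E$, so that
\begin{equation}\label{Core}
\sum_n\frac{A_n}{n}\,\zeta^n=\sum_k\frac{b_k}{k}\Big(p\sum_{j\geq0}W^p_j\,\zeta^{j+1}\Big)^k.
\end{equation}
For $\zeta=1/(pz_p(\omega))$, this equals $F^N_{p'}(\omega)$ by Proposition \ref{PropWalk}.

\medskip

\textbf{2. Decomposition along the cluster.} On the event that defines $A_n$, all boundary edges are open at time $p$. By (D3), their cluster $\mathfrak{c}$ at that time is finite. Let $f$ be the face of $\mathfrak{c}$ that contains infinitely many vertices, and let $k$ be its degree. Let $\h$ be the hull made of $\mathfrak{c}$ and the contents of its other faces, and let $E$ be its exterior. By (D1) and (D2), we have $T^N(\h)>p'$. Inside $\h$, an edge is therefore open at time $p$ if and only if its label is at most $p$.

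A given hull $\h$ arises in this way exactly when the following three conditions hold.
\begin{itemize}
\item[(a)] The boundary edges and the edges of $f$ have labels at most $p$, and belong to the same component of the graph formed by the edges of $\h$ with labels at most $p$.
\item[(b)] $T^N(\h)>p'$.
\item[(c)] Every inner edge of $E$ with an endpoint on $\partial E$ has a label larger than $\min(p,T^N_v)$, where $v$ is its other endpoint.
\end{itemize}
Condition (a) involves only $\h$ and its labels. Merging $\h$ into one vertex gives the graph $E/\partial E$. By Lemma \ref{LemHidden}, conditions (b) and (c) together form an event that involves only $E$ and the labels of its inner edges. Let $a_k$ be the $\mathsf{S}_k$-measure of this event. Summing $w(\h)$ times the probability of (a) over $\h$ gives $W^p_{n,k}$, and Lemma \ref{LemMarkov} yields
\begin{equation}\label{Cluster}
A_n=\sum_k\frac{a_k}{k}\,W^p_{n,k}.
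\end{equation}

\medskip

\textbf{3. Comparison.} Take $n=2$ and glue the two boundary edges to obtain $M$. By Lemma \ref{LemHidden}, the event $\{T^N>p'\}$, and the value of $K^N_p$ on it, do not depend on the labels of these edges. The term of index $2k$ in (\ref{Cluster}) is therefore
$$\frac{a_{2k}}{2k}\,W^p_{2,2k}=p^2\,\P(K^N_p=k,\ T^N>p').$$
Combining this with (\ref{Cluster}) and (\ref{Ratio}), we get
$$\sum_{\ell\geq1}\frac{A_{2\ell}}{2\ell}\big(pz_p(\omega)\big)^{-2\ell}=\frac{1}{m_p^2}\sum_{k\geq1}\P(K_p^N=k,\ T^N>p')\,\Gamma_k\Big(\frac{m_p}{z_p(\omega)}\Big).$$
The left-hand side is $F^N_{p'}(\omega)$ by the first step.
\end{proof}

\begin{Rk}
The decomposition (\ref{Core}), with no condition on labels or freezing times, gives
\begin{equation}\label{DefF}
F(\omega):=\sum_n\frac{C_n}{n}\,\omega^{-n}=\sum_k\frac{S_k}{k}\,G(\omega)^k.
\end{equation}
By Lemma \ref{LemGeo}, nothing is frozen before time $y^{-2}$. Thus $F^N_{p'}=F$ when $p'<y^{-2}$.
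\end{Rk}

We can now bound the unfrozen cluster uniformly in $N$.

\begin{Cor}\label{CorTight}
Let $0<p<p'<1$, where $p'$ is a multiple of $2^{-N}$. Then
$$\E\Big[\sqrt{K_p^N}\,;\ T^N>p'\Big]\leq\frac{4m_p^2}{m_{p'}^2}\,\Gamma_\infty\Big(\frac{m_{p'}}{z_{p'}(u_p)}\Big)<\infty.$$
\end{Cor}

\begin{proof}
We use (\ref{Key}) twice with $\omega=u_p$. At level $p$, the argument of $\Gamma$ is $1$, and (\ref{GammaLow}) bounds the expectation above by $4m_p^2F^N_{p'}(u_p)$. At level $p'$, the identity applies because $u_p>u_{p'}$, and gives $F^N_{p'}(u_p)\leq m_{p'}^{-2}\,\Gamma_\infty(m_{p'}/z_{p'}(u_p))$. This is finite since $z_{p'}(u_p)>m_{p'}$.
\end{proof}

\subsection{Proof of Theorem \ref{ThExist}}

We view $M$, its labels and $(T_v^N)$ as a rooted map with marks in $[0,1]$, with the local topology. The law of $M$ is fixed, so this sequence is tight. We choose a subsequence along which it converges in law, and denote the limiting times by $(T_v)$. The limiting labelled map has the original law. Algorithm \ref{AlgFreeze} does not use the root, so the limit is invariant under re-rooting. By Skorokhod's representation theorem, we may assume that the convergence is almost sure. It remains to check Definition \ref{DefFrozen}.

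\medskip

\textbf{There are no ties.} By Lemma \ref{LemHidden}, the label of the root edge is independent of $T^N$. It is therefore independent of $T$, and almost surely different from it. By re-rooting, $U_e\neq\min(T_v,T_{v'})$ for every edge $e=vv'$. Consequently, for each fixed $p$, almost surely the state of every edge at time $p$ converges along the subsequence. Property (D1) also passes to the limit: the endpoints of an edge that is open at some time have the same freezing time.

\medskip

\textbf{Frozen clusters are infinite.} Suppose that $T_v<1$ and let $r\geq1$. For large $N$, (D1) and (D2) give a path from $v$ to the sphere of radius $r$ around $v$, within the ball, whose vertices have time $T^N_v$ and whose labels are at most $T_v^N$. The same path occurs for infinitely many $N$. In the limit, it is open at time $T_v$. Hence the cluster of $v$ is infinite at time $T_v$ and at all later times.

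\medskip

\textbf{Unfrozen clusters are finite.} Let $p<p'$ be dyadic numbers in $(0,1)$. Write $|\cdot|$ for the number of edges. For $k,n\geq1$, Fatou's lemma and Corollary \ref{CorTight} give
\begin{align*}
\P(T>p',\ |\Cl_p|>n)&\leq\liminf_N\P(T^N>p',\ |\Cl^N_p|>n)\\
&\leq\frac{C(p,p')}{\sqrt k}+\P(M\text{ has a hull $\h$ of perimeter at most $2k$ with }|\h|>n).
\end{align*}
The last term tends to $0$ as $n\to\infty$, by Lemma \ref{LemGeo}. Letting then $k\to\infty$, we find that $\Cl_p$ is almost surely finite on $\{T>p'\}$. By re-rooting, this holds simultaneously for all edges and all such pairs $(p,p')$.

Suppose now that some vertex $v$ has an infinite cluster at a time $s<T_v$. Both endpoints of any edge of this cluster have freezing time $T_v$. Choosing dyadic numbers $s<p<p'<T_v$ gives a contradiction. This completes the proof. \qed

\section{Freezing time and self-organized criticality}

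In this section, $(T_v)$ is any of the limits constructed above, and $\mu$ is the law of $T$. By Lemma \ref{LemGeo}, we have $T\geq y^{-2}$ almost surely. We fix $p_0\in(0,\min(y^{-2},p_c))$.

\subsection{Stopping at the freezing time}

For $p\in(0,1)$ and $\omega>u_p$, let
$$X_p(\omega):=\frac{1}{m_p^2}\,\Gamma_{K_p}\Big(\frac{m_p}{z_p(\omega)}\Big)\ \text{ on }\{T>p\},\qquad\Theta_p(\omega):=\frac{1}{m_p^2}\,\Gamma_\infty\Big(\frac{m_p}{z_p(\omega)}\Big),$$
and $F_p(\omega):=\E[X_p(\omega);T>p]$. The coefficients of $\Gamma_k$ are bounded by those of $\Gamma_\infty$. Thus $X_p\leq\Theta_p$, and $F_p$ is analytic in a complex neighbourhood of $(u_p,\infty)$.

\begin{Lem}\label{LemCons}
For $0<p\leq p'<1$ and $\omega>u_p$, we have $\E[X_p(\omega);T>p']=F_{p'}(\omega)$. Moreover, $F_{p_0}(\omega)=F(\omega)$ for $\omega>u_{p_0}$.
\end{Lem}

\begin{proof}
Let $p''\in(p',1)$ be a point that is not an atom of $\mu$. The event $\{T^N>p''\}$ does not change if $p''$ is rounded down to a multiple of $2^{-N}$. So for large $N$, Proposition \ref{PropKey} shows that
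$$\frac{1}{m_s^2}\,\E\Big[\Gamma_{K^N_s}\Big(\frac{m_s}{z_s(\omega)}\Big)\,;\ T^N>p''\Big]$$
takes the same value for $s=p$ and $s=p'$. On $\{T>p''\}$, the cluster $\Cl_s$ is finite. Almost surely on this event, we therefore have $\Cl_s^N=\Cl_s$ and $K^N_s=K_s$ for all large $N$ in the subsequence. Bounded convergence gives
$$\E[X_p(\omega);T>p'']=\E[X_{p'}(\omega);T>p''],$$
and we let $p''$ decrease to $p'$. If $p=p'=p_0$ and $p''<y^{-2}$, the quantity considered above equals $F(\omega)$ for all large $N$, by the remark after Proposition \ref{PropKey}. This gives the second claim.
\end{proof}

\begin{Prop}\label{PropStop}
For every $p\in(p_0,1)$ and $\omega>u_{p_0}$,
\begin{equation}\label{Stop}
F(\omega)=F_p(\omega)+\int_{(p_0,p]}\Theta_s(\omega)\,\mu(ds).
\end{equation}
\end{Prop}

\begin{proof}
Take a subdivision $p_0=s_0<\cdots<s_r=p$. By Lemma \ref{LemCons},
$$F_{s_j}(\omega)-F_{s_{j+1}}(\omega)=\E[X_{s_j}(\omega);\ s_j<T\leq s_{j+1}].$$
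Let $\tau$ be the last point of the subdivision strictly before $T$. Summing over $j$ gives
$$F(\omega)-F_p(\omega)=\E[X_\tau(\omega);\ p_0<T\leq p].$$

On the event $\{p_0<T\leq p\}$, an endpoint of the root edge has an infinite cluster at time $T$. All vertices of this cluster have freezing time $T$. Since there are no ties, all its labels are strictly smaller than $T$. Thus $|\Cl_s|\to\infty$ as $s\uparrow T$, and Lemma \ref{LemGeo} implies that $K_s\to\infty$.

When the mesh of the subdivision tends to $0$, we get $\tau\to T$ and $K_\tau\to\infty$. The ratio $m_s/z_s(\omega)$ is continuous in $s\in[p_0,p]$ and smaller than $1$. Hence $X_\tau(\omega)$ is bounded and converges to $\Theta_T(\omega)$, which proves (\ref{Stop}).
\end{proof}

\subsection{Proof of Theorem \ref{ThExact}: law of the freezing time}

We identify $\mu$ by comparing the singularities of the terms of (\ref{Stop}). Fix $p\in(p_c,1)$.

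For $s\in[p_0,p]$, the function
$$\sigma_s(\omega)^2:=\frac{z_s(\omega)^2-m_s^2}{(\omega-u_s)^2}$$
is analytic in $\omega$ outside $[-\rho,\rho]$ and jointly continuous in $(s,\omega)$. It is positive on $(\rho,\infty)$, because $z_s$ is strictly convex with minimum $m_s$, and its value at $u_s$ is $m_sz_s''(u_s)$. By compactness, its square root $\sigma_s$ is analytic and does not vanish in a complex neighbourhood of $(\rho,\infty)$ that is independent of $s$. Therefore
\begin{equation}\label{Pole}
\Theta_s(\omega)=\frac{z_s(\omega)}{m_s^2(\omega-u_s)\sigma_s(\omega)}-\frac{1}{m_s^2}=\frac{\gamma_s}{\omega-u_s}+R_s(\omega),\qquad\gamma_s:=\frac{1}{\sqrt{m_s^3\,z_s''(u_s)}},
\end{equation}
where $R_s$ is analytic in this neighbourhood and jointly continuous.

By (\ref{DefC}) and (\ref{DefF}), the only singularity of $-F'$ on $(\rho,\infty)$ is a simple pole at $y$, with residue $\kappa$. Thus $F(\omega)+\kappa\log(\omega-y)$ extends analytically near $(\rho,\infty)$. We also have
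$$-\log(\omega-y)=\int_{u_p}^y\frac{du}{\omega-u}-\log(\omega-u_p).$$
Inserting these expressions in (\ref{Stop}), we obtain for $\omega>u_{p_0}$ that
\begin{equation}\label{Stieltjes}
\int_{(p_0,p]}\frac{\gamma_s\,\mu(ds)}{\omega-u_s}-\kappa\int_{u_p}^y\frac{du}{\omega-u}=-\kappa\log(\omega-u_p)+H_p(\omega)-F_p(\omega),
\end{equation}
where $H_p$ is analytic near $(\rho,\infty)$ and real on this interval.

The left-hand side of (\ref{Stieltjes}) is the Stieltjes transform of a finite signed measure. The right-hand side is analytic near $(u_p,\infty)$ and real on this interval. By the Stieltjes inversion formula, the signed measure vanishes on $(u_p,\infty)$. In other words, the image of $\gamma_s\,\mu(ds)$ under $s\mapsto u_s$ coincides on $(u_p,\infty)$ with $\kappa\mathbf{1}_{\{u<y\}}\,du$. Since $p$ is arbitrary and $u_{p_c}=y$, we conclude that on $[0,1)$,
$$\mu(ds)=\frac{\kappa\,|u_s'|}{\gamma_s}\,\mathbf{1}_{\{s>p_c\}}\,ds.$$
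Finally, $z_s''(u_s)=\frac{1-s}{s}G''(u_s)$, and (\ref{Defu}) gives $|u_s'|=1/((1-s)^2G''(u_s))$. This is the announced density. \qed

\subsection{Proof of Theorem \ref{ThExact}: tail of the perimeter}

Fix $p\in[p_c,1)$. The identity (\ref{Stieltjes}) is also valid for $p=p_c$, and we now know that its left-hand side is zero. By analytic continuation,
$$F_p(\omega)=-\kappa\log(\omega-u_p)+H_p(\omega),\qquad\omega>u_p.$$
Put $x=m_p^2/z_p(\omega)^2$ and
$$g_\ell:=\binom{2\ell}{\ell}4^{-\ell}\;\E\Big[\frac{K_p+1}{K_p+\ell}\,;\ T>p\Big],$$
so that $\sum_{\ell\geq1}g_\ell\,x^\ell=m_p^2F_p(\omega)$. As a function of $\omega$, the quantity $1-x$ has a double zero at $u_p$. Hence, as $\omega\downarrow u_p$,
$$\frac{dx}{d\omega}\sim-\frac{2(1-x)}{\omega-u_p},\qquad F_p'(\omega)\sim-\frac{\kappa}{\omega-u_p}.$$
It follows that
$$\sum_{\ell\geq1}\ell g_\ell\,x^{\ell-1}\underset{x\uparrow1}{\sim}\frac{\kappa m_p^2}{2(1-x)}.$$
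Karamata's Tauberian theorem gives $\sum_{\ell\leq L}\ell g_\ell\sim\kappa m_p^2L/2$. Since $(g_\ell)$ is decreasing, we deduce that $g_\ell\sim\kappa m_p^2/(2\ell)$.

Let $\pi(t):=\P(T>p,\ K_p+1>t)$. By Stirling's formula and an integration by parts,
$$(\ell-1)\int_0^\infty\frac{\pi(t)\,dt}{(t+\ell-1)^2}=\E\Big[\frac{K_p+1}{K_p+\ell}\,;\ T>p\Big]\underset{\ell\to\infty}{\sim}\frac{\kappa m_p^2}{2}\sqrt{\frac{\pi}{\ell}}.$$
The Tauberian theorem for Stieltjes transforms \cite[Theorem 1.7.4]{BGT} then yields
$$\int_0^L\pi(t)\,dt\underset{L\to\infty}{\sim}2\kappa m_p^2\sqrt{\frac{L}{\pi}}.$$
By the monotone density theorem \cite[Theorem 1.7.2]{BGT}, we get $\pi(t)\sim\kappa m_p^2/\sqrt{\pi t}$. This is the second statement of Theorem \ref{ThExact}. \qed

\end{document}
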